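# Sharp arm asymptotics and natural parametrization for critical Ising interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the critical Ising model on $\mathbb Z^2$, we find the asymptotics of the probability that $N$ spin interfaces all pass through a fixed set of lattice sites. It is a constant times $R^{-(16N^2-1)/24}$ times the Green's function of multiple $\mathrm{SLE}_3$, where $R$ is the conformal radius. The estimate is uniform over simply connected lattice domains. We deduce that alternating arm probabilities obey pure power laws, and that the interface, run at constant lattice speed, converges to $\mathrm{SLE}_3$ in its natural parametrization.

## 1. Introduction

### 1.1 Previous results

The critical Ising spin interface converges to $\mathrm{SLE}_3$ modulo reparametrization [CS, CDHKS]. Wu [Wu] showed that $2N$ alternating arms reach distance $L$ with probability $L^{-A+o(1)}$, where
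$$A=A_N=\frac{16N^2-1}{24}.$$

Feng, Wu and Yang [FWY] constructed the Green's function of multiple SLE. They also proved two-sided bounds of order $\varepsilon^A$ for the probability that all Ising interfaces reach a hole of radius $\varepsilon$. In these results the mesh tends to zero first. They do not describe the lattice scale, which governs the length of the interface.

Sharp lattice estimates and natural parametrization are known for loop-erased random walk [BLV, LV] and for site percolation on the triangular lattice [GPS, HLS, DGLZ]. A recent preprint [OAI] obtains convergence of the counting measure, with a pure power normalization, for random-cluster interfaces in a square with $1\le q<4$. For $q=2$ that is the $\mathrm{SLE}_{16/3}$ curve, not the spin interface. A power rate of convergence for Ising interfaces is announced in [BR]; we do not use it.

For spin interfaces, to our knowledge, neither up-to-constants estimates for interior alternating arms nor convergence of the length were known. We prove both, with exact asymptotics.

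### 1.2 Setting

We use the nearest-neighbour model on $\mathbb Z^2$ at $\beta_c=\frac12\log(1+\sqrt2)$. To resolve checkerboard plaquettes, we let paths use the north-east diagonal of every plaquette. The interaction is unchanged.

Paths thus live on a triangular lattice, and each site is the centre of a hexagonal *tile*. A tile edge is *long* if it is dual to an edge of $\mathbb Z^2$, and *short* otherwise. The edges between opposite spins form disjoint simple curves. The number of long edges of such a curve is its usual number of steps. We identify $\Lambda_r=\mathbb Z^2\cap[-r,r]^2$ with the union of its tiles.

A *polygon* $S$ is a Jordan domain $D\ni0$ made of tiles, together with signs on the adjacent exterior tiles. Its Ising measure is $\mathbb P_S$. Its *marked points* are the boundary vertices where the sign changes, and its *interfaces* join them in pairs.

Let $\varphi:D\to\mathbb D$ be conformal with $\varphi(0)=0$ and $\varphi'(0)=1/R>0$. If there are $n=2N$ marked points $x_j$, in cyclic order, write $\varphi(x_j)=\zeta_j=e^{i\theta_j}$ and set
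$$\mathcal Z(\theta)=\operatorname{Pf}\Big(\frac1{|\zeta_j-\zeta_k|}\Big)_{j<k},\qquad G(\theta)=\frac{\prod_{j<k}|\zeta_j-\zeta_k|^{2/3}}{\mathcal Z(\theta)},\qquad \mathcal G(S)=R^{-A}G(\theta).$$
Up to a constant, $G$ is the Green's function of [FWY] for the Ising mixture of link patterns.

A *local event of scale* $m\ge1$ is an event that is determined by the unordered collection of intersections of the $N$ interfaces with $\Lambda_m$, and that requires all of them to be nonempty. The largest is
$$E_m=\{\text{all }N\text{ interfaces touch }\Lambda_m\}.$$
Constants $c,C>0$ and $m_0$ depend only on $N$ unless stated otherwise.

### 1.3 Results

**Theorem 1 (lattice Green's function).** *For each local event $E$ of scale $m$ there is $\mathfrak c(E)\in[0,Cm^A]$ such that, for every polygon with $2N$ marked points and $R\ge20m$,*
$$\big|\mathbb P_S(E)-\mathfrak c(E)\,\mathcal G(S)\big|\le C\Big(\frac mR\Big)^Ae^{-c\sqrt{\log(R/m)}}.\tag{1}$$
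*Moreover $\mathfrak c(E_m)\ge cm^A$ for $m\ge m_0$. If $N=1$ and $E$ is the event that the interface uses a given long edge of the tile of $0$, then $\mathfrak c(E)=\mathfrak c_1>0$ does not depend on the edge.*

We prove (1) also for $\mathbb E_S[\Psi\mathbf 1_E]$, with a constant $\mathfrak c(E,\Psi)$. Here $\Psi\ge0$ is any function of the spins in $\Lambda_m$ with full-plane mean one. Choosing $\Psi$ to cancel the couplings in a hole covers the annulus with free inner boundary studied in [FWY].

Let $\pi_N(m,L)$ be the full-plane probability that at least $2N$ disjoint arcs separating opposite spins cross $\Lambda_L\setminus\Lambda_m$. This is the alternating $2N$-arm event.

**Theorem 2 (pure power laws).** *We have $c(m/L)^A\le\pi_N(m,L)\le C(m/L)^A$ for $m_0\le m\le L$. For each $m\ge m_0$, the limit $\lim_{L\to\infty}L^A\pi_N(m,L)$ exists in $(0,\infty)$.*

Let $\Omega$ be a bounded Lipschitz Jordan domain with distinct boundary points $a,b$. For $\delta>0$ take a polygon with two marked points whose sites form a simply connected subgraph of $\mathbb Z^2$. Assume that, after scaling by $\delta$, its boundary is within $O(\delta)$ of $\partial\Omega$ as a curve, and that its marked points tend to $a,b$. Let $\gamma_\delta$ be the rescaled interface, run so that each step takes time $\delta^{11/8}$.

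**Theorem 3 (natural parametrization).** *There is $c_*\in(0,\infty)$, independent of $(\Omega,a,b)$, such that $\gamma_\delta$ converges in law to chordal $\mathrm{SLE}_3$ parametrized by $c_*$ times its $11/8$-dimensional Minkowski content. The convergence is in the uniform norm, with curves frozen at their endpoints, jointly with the total duration.*

### 1.4 Method

Section 3 proves a power-rate formula for boundary correlations in arbitrarily rough domains. Its key step is an exact inequality, (9), that recovers a boundary correlation from bulk data. Section 4 deduces that $\mathcal G$ is a martingale up to errors that are summable over scales. This gives up-to-constants bounds in Section 5, without an arm-separation lemma. A contraction argument then gives Theorem 1.

Published scaling-limit theorems enter only in Sections 7 and 8.

## 2. Preliminaries

Scales are assumed large where necessary. The *gap* of a polygon is the smallest angular length of the arcs between the $\zeta_j$.

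We use two standard consequences of the Beurling and Koebe estimates [La]. First,
$$\operatorname{diam}\varphi(B)\le C(\operatorname{diam}B/R)^{1/2}\quad\text{for connected }B\subset\overline D.\tag{2}$$
Second, on $D_t=\{|\varphi|<1-t\}$ we have $\operatorname{dist}(z,\partial D)\ge cRt^2$ and $|z|\le Rt^{-2}$, and both $R|\varphi'|$ and its reciprocal are at most $Ct^{-3}$.

### 2.1 Exploration

To explore an interface from a marked point is to reveal the tiles along it one at a time. The unrevealed component of $0$ is again a polygon, and the conditional law in it is its Ising measure.

Suppose $\Lambda_r\subset D$. Explore from every marked point until the curve ends or first touches $\Lambda_r$. Call the resulting polygon $S_r$, and let $K_r$ be the number of explorations that reach $\Lambda_r$. Their tips are the marked points of $S_r$. The order of exploration is irrelevant, and $(S_r)_{r'}=S_{r'}$ for $r'\le r$.

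An *$r$-state* is a polygon containing $\Lambda_r$ with $n$ marked points, all on $\partial\Lambda_r$. Its conformal radius lies in $[r,10r]$. We put $\mathcal G=0$ on polygons with fewer than $n$ marked points.

### 2.2 Crossing estimates

The input is the box-crossing property of the critical FK-Ising model: crossing probabilities of rectangles of fixed shape are bounded away from $0$ and $1$, uniformly in the scale and the boundary conditions [DHN].

**Lemma 2.1.** *Let $L\ge2r$. The laws of the spins in $\Lambda_r$ under any two polygons containing $\Lambda_L$ have ratio at most $1+C(r/L)^c$.*

*Proof.* Let $Z(\alpha,\xi)$ be the partition function of $\Lambda_L\setminus\Lambda_r$ with inner spins $\alpha$ and outer spins $\xi$. By FKG,
$$\frac{Z(\alpha,\xi)Z(+,+)}{Z(\alpha,+)Z(+,\xi)}$$
is decreasing in $\alpha$ and in $\xi$. It therefore lies between $1$ and $(Z(+,+)/Z(+,-))^2$. The ratio $Z(+,-)/Z(+,+)$ is the wired FK probability that the annulus is not crossed, which is at least $\max(c,1-C(r/L)^c)$. ∎

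Combine this with the Edwards–Sokal coupling and FKG. A spin crossing or circuit of given sign and fixed shape, at proportional distance from all fixed spins, then has probability bounded below. We call this *RSW*.

**Lemma 2.2.** *Fix some spins. Let $W$ be a set of unfixed sites in an annulus with radii $r$ and $L\ge3r/2$. Suppose every neighbour of $W$ in the annulus is in $W$ or is fixed to $+$. Given the spins outside $W$, a $-$ path in $W$ crosses the annulus with probability at most $(r/L)^c$.*

*Proof.* The law in $W$ dominates the restriction to $W$ of the model in the whole annulus with $-$ boundary conditions. Apply RSW in concentric annuli. ∎

**Lemma 2.3.** *Let $S$ have $n$ marked points and gap at most $s$, where $s\ge R^{-1/10}$. With probability at least $1-Cs^c$, some interface has a $\varphi$-image of diameter at most $C\sqrt s$.*

*Proof.* Let $I=(x_1x_2)$ be an arc of angular length at most $s$, say of sign $-$. Let $U$ consist of the tiles of $D$ meeting $\{|\varphi-\zeta_1|<\sqrt s\}$ and the tiles they separate from $0$. It is cut off by a crosscut, and $\operatorname{diam}\varphi(U)\le C\sqrt s$.

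Explore from every other marked point on $\partial U$ until the curve reaches this crosscut or ends. If one ends, we are done. Otherwise let $Q$ be the component of $U$ minus these curves that is adjacent to $I$. If $Q$ does not reach the crosscut, the interface from $x_1$ stays in $\overline U$.

So assume $Q$ is a topological rectangle whose ends are $I$ and an arc of the crosscut. Its sides are lined with fixed $+$ tiles, and it contains no fixed $-$ tile. The extremal distance between its ends is at least $c\log(1/s)$. It suffices to show that a $-$ path joins the ends with probability at most $Cs^c$.

We follow an argument of [KS]. Cut $Q$ into at least $c\log(1/s)$ consecutive rectangles of extremal length greater than $\pi(M+1)^2$, where $M$ is a large constant. In one of them, let $d$ be the infimum of the lengths of crosscuts joining the two sides. We may assume $d\ge c$, since otherwise no $-$ path passes. Choose such a crosscut of length at most $2d$, and a point $z$ on it.

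No path inside $B(z,Md)$ joins the two ends of this rectangle. Otherwise the Euclidean metric on $B(z,(M+1)d)$, applied to the side-to-side curves, would bound its extremal length by $\pi(M+1)^2$.

Hence, on one side of the chosen crosscut, the adjacent component of the rectangle within $B(z,Md)$ does not reach the end. Every crossing traverses $B(z,Md/2)\setminus B(z,Md/4)$ inside that component. Lemma 2.2 blocks this with probability at least $c$, whatever happens in the other rectangles. ∎

## 3. Boundary correlations in rough domains

For distinct vertices $a_1,\dots,a_{2k}$ of $\partial D$, assign signs to the boundary edges so that they change exactly at these vertices. Let $\langle a_1\cdots a_{2k}\rangle$ be the resulting partition function divided by the one with $+$ boundary.

By Kramers–Wannier duality, this is a spin correlation of a ferromagnet with free boundary on the graph of tile edges in $\overline D$. Its couplings satisfy $\tanh J=\sqrt2-1$ on long edges and $\tanh J=1$ on short ones. Two facts follow.

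- For points in cyclic order, $\langle a_1\cdots a_{2k}\rangle=\operatorname{Pf}(\langle a_ia_j\rangle)_{i<j}$, by [GBK].
- By Griffiths' inequality, $\langle ab\rangle$ decreases when $D$ shrinks with $a,b$ remaining on its boundary.

**Proposition 3.1.** *There is $c_1\in(0,1/2)$ such that every polygon admits numbers $\alpha_a>0$, indexed by its boundary vertices, with*
$$\langle ab\rangle=\frac{\alpha_a\alpha_b}{|\varphi(a)-\varphi(b)|}\big(1+O(R^{-c_1})\big)\qquad\text{whenever }|\varphi(a)-\varphi(b)|\ge R^{-c_1}.$$

### 3.1 The fermion

Let $\Gamma$ be the graph of tile edges in $\overline D$ with the short edges contracted. Its bounded faces are quadrilaterals, one for each site of $D$. Its vertices have degree at most four. Those of degree at most three lie on the boundary, and every boundary vertex is within a bounded number of steps of one of them.

A *corner* is an incidence between a vertex and a face. For a boundary vertex $a$, let $o_a$ be its exterior corner. Let $X_a(o)=\mathbb E^+[\chi_o\chi_{o_a}]$ be the Kadanoff–Ceva fermion, where $\chi$ is the product of the disorder and the spin at a corner. We use its standard algebraic properties [CCK, CHI].

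1. $X_a$ is real and lives on a double cover of the corners. It changes sign around each edge, each bounded face, and each vertex other than $a$. The corner $o_a$ is split into two copies, one for each adjacent edge, with values $1$ and $-1$.
2. Three consecutive corners around an edge satisfy $X(o_-)+X(o_+)=\sqrt2X(o)$.
3. $|X_a(o_b)|=\langle ab\rangle$.

For a real linear combination $X$ of these functions, define $H=H[X]$ by
$$H(v)-H(u)=X(o)^2$$
at each corner $o$ between a vertex $v$ and a face $u$. Property 2 makes this consistent, provided each boundary edge has its own exterior value. The exterior value can change only across a split corner.

Put $q(x,y)=x^2+y^2-2\sqrt2xy$. By property 2, the increment of $H$ from a vertex along an edge is $q(x,y)$, where $x,y$ are the values at that vertex's two corners adjoining the edge. The increment from a site across an edge is likewise $-q(x,y)$. If $x_{d+1}=-x_1$, then
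$$\sum_{i=1}^dq(x_i,x_{i+1})\ge\big(2-2\sqrt2\cos(\pi/d)\big)\sum_{i=1}^dx_i^2.\tag{3}$$

Thus every $H[X]$ is superharmonic for the *site walk*, which is simple random walk on the sites, stopped on leaving $D$. Normalize $H_a=H[X_a]$ to have exterior value $0$. Then $H_a\ge0$.

Let the *vertex walk* be simple random walk on $\Gamma$, killed with probability $1/10$ at each visit to a vertex of degree at most three. At such a vertex, $H_a(v)$ is the square of $X_a$ at the exterior corner. So (3) shows that $H_a$ is subharmonic for the vertex walk away from $a$.

For a vertex $v$ of a site $u$,
$$H_a(u)\le H_a(v)\le CH_a(u).\tag{4}$$
Indeed, positivity and superharmonicity bound the four increments at $u$ by $3H_a(u)$. If all four values of $q$ vanish, then $x_{i+1}=(\sqrt2\pm1)x_i$, and antiperiodicity forces $x=0$. Homogeneity gives (4).

Finally, $X$ corresponds linearly to an s-holomorphic function $F$ on the edges. We normalize it so that
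$$H(u')-H(u)=\operatorname{Re}\big[F(e)^2(u'-u)\big]\tag{5}$$
for sites $u,u'$ separated by $e$. We use the following estimate [CS, Theorem 3.12]. If $|H|\le M$ on a ball of large radius $d$ in $D$, then near its centre
$$|F|\le CM^{1/2}d^{-1/2},\qquad|F(e)-F(e')|\le CM^{1/2}d^{-3/2}\quad(e\sim e').\tag{6}$$

**Lemma 3.2.** *There is $c_0>0$ such that the following holds. Start either walk at $z$ with $|\varphi(z)|\le1-R^{-c_0}$. Its $\varphi$-image can be coupled with Brownian motion from $\varphi(z)$, stopped on $\partial\mathbb D$, so that the two curves are within $CR^{-c_0}$ with probability at least $1-CR^{-c_0}$.*

*Proof.* For small $c_0$ we have $|z|\le R^{1.01}$. By Beurling's estimate, Brownian motion from $z$ leaves $D$ before time $R^{2.1}$, except with polynomially small probability. Until it nears $\partial D$, either walk is simple random walk on a square lattice. Skorokhod embedding keeps it within $R^{3/4}$ of the Brownian motion during this period, with the same type of exception.

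Stop when the Brownian motion is within $2R^{3/4}$ of $\partial D$. Each process has a uniformly positive chance of terminating in each dyadic annulus around that point. So both terminate before moving a further $R^{7/8}$, again with a polynomially small exception. Apply (2). ∎

### 3.2 Proof of Proposition 3.1

Let $\varepsilon$ be a sufficiently small power of $1/R$, and let $\tau$ be a sufficiently small power of $\varepsilon$. Write $\zeta_a=\varphi(a)$.

**Step 1: an a priori bound.** For $c\varepsilon\le s\le1$ we claim that
$$H_a(v)\le CH_a(0)/s\qquad\text{if }|\varphi(v)-\zeta_a|\ge s.\tag{7}$$
Assume $H_a(v)>0$. As in [CS], the maximum principle gives a path from $v$ to $a$ on which $H_a\ge H_a(v)$. By (4), $H_a\ge cH_a(v)$ at the adjacent sites.

Work in the disc, in the half-annulus $s/3<|w-\zeta_a|<2s/3$. Start the site walk in a ball of radius $cs$ in its middle. By Lemma 3.2, with probability at least $c$ the walk stays in the half-annulus and exits through its left end. The same holds for the right end.

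One trajectory of each kind together form a crosscut, which must meet our path. Therefore all trajectories of at least one kind meet the path. Superharmonicity gives $H_a\ge cH_a(v)$ throughout the ball. The walk from $0$ reaches the ball with probability at least $cs$, which proves (7).

In particular $H_a(0)>0$, because $H_a(b)=\langle ab\rangle^2>0$. In Steps 2 and 3, rescale $X_a$ so that $H_a(0)=1$.

**Step 2: identification of $H_a$.** Suppose $1-|\varphi(v)|\asymp\varepsilon$ and $|\varphi(v)-\zeta_a|\ge2\varepsilon^{1/3}$. The vertex walk from $v$ reaches $\{|\varphi-\zeta_a|\le\varepsilon^{1/3}\}$ with probability $O(\varepsilon^{2/3})$. By subharmonicity and (7), $H_a(v)\le C\varepsilon^{1/3}$.

On $D_{\varepsilon/2}$, (6) and (7) give $H_a\le C/\varepsilon$ and $|F|^2\le C/(R\varepsilon^3)$. The second bound controls both the increments of $H_a$ and the difference between its vertex and site values.

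Stop the two walks on leaving $D_\varepsilon$. Subharmonicity bounds $H_a$ above by an exit average, and superharmonicity bounds it below by another. By Lemma 3.2, both averages are within $R^{-c}\varepsilon^{-C}\le\varepsilon$ of the Brownian exit average.

The Brownian average is the Poisson integral of a positive measure on $|w|=1-\varepsilon$. This measure has mass $1+O(\varepsilon)$, and all but $O(\varepsilon^{1/3})$ of it lies within $2\varepsilon^{1/3}$ of $\zeta_a$. Hence, on $D_{\tau/2}$,
$$H_a=\operatorname{Re}\Phi_a+O(\varepsilon^{1/3}\tau^{-2}),\qquad\Phi_a=\frac{\zeta_a+\varphi}{\zeta_a-\varphi}.$$

**Step 3: identification of $F_a$.** Sum (5) along horizontal and vertical segments of length $R\varepsilon^{1/6}$, and use (6). On $D_\tau$ this gives
$$F_a^2=\Phi_a'+O(R^{-1}\varepsilon^{1/6}\tau^{-C}).$$
Now $|\Phi_a'|\ge\tau^C/R$, and $F_a$ varies slowly by (6). So, for one branch of the square root on all of $D_\tau$,
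$$F_a=\sqrt{\Phi_a'}\,\big(1+O(\varepsilon^{1/6}\tau^{-C})\big).\tag{8}$$

**Step 4: returning to the boundary.** Undo the rescaling, and suppose $d=|\zeta_a-\zeta_b|\ge\tau^{1/10}$. Write
$$H[X_a+\lambda X_b]=H_a+2\lambda H_{ab}+\lambda^2H_b.$$
By properties 1 and 3, we can take the exterior value of $H_{ab}$ to be $0$ on one arc between $a$ and $b$, and $J$ on the other, where $|J|=2\langle ab\rangle$.

Let $\omega(u)$ be the probability that the site walk from $u$ exits through the second arc. Superharmonicity gives $H[X_a+\lambda X_b]\ge2\lambda J\omega$ for every real $\lambda$. Taking the discriminant, we get
$$|H_{ab}(u)-J\omega(u)|^2\le H_a(u)H_b(u).\tag{9}$$

Take sites $u,u'$ whose images are at distance about $2\tau$ from the midpoints of the two arcs. Then $|\omega(u)-\omega(u')|=1-O(\tau/d)$. At both sites, $H_a\le C\tau d^{-2}H_a(0)$, and similarly for $b$.

The increments of $H_{ab}$ are given by (5) with $F_aF_b$ in place of $F^2$. Also
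$$\sqrt{\Phi_a'\Phi_b'}=\pm\frac{2i}d\Big(\log\frac{\zeta_b-\varphi}{\zeta_a-\varphi}\Big)'.$$
The argument of the last fraction changes by $\pm\pi+O(\tau/d)$ between $u$ and $u'$. Sum along a path in $D_\tau$ of length at most $R\tau^{-C}$, using (8). With (9), this gives
$$2\langle ab\rangle=\frac{2\pi}d\sqrt{H_a(0)H_b(0)}\,\big(1+O(\tau^{1/2})\big).$$
Set $\alpha_a=\sqrt{\pi H_a(0)}$. ∎

## 4. The Green's function is almost a martingale

The identity $\mathcal Z^2=\operatorname{Hf}(|\zeta_j-\zeta_k|^{-2})$, where $\operatorname{Hf}$ is the hafnian (see [PW]), gives $\mathcal Z\ge2^{-N}$. Hence
$$c\,\mathrm{gap}^C\le G\le C\,\mathrm{gap}^{2/3}.\tag{10}$$
The derivatives of $G$ and $\mathcal Z$ up to order three are $O(\mathrm{gap}^{-C})$. In particular $G$ is uniformly Hölder continuous.

Write $\cot_k=\cot\frac{\theta_k-\theta_1}2$, and similarly $\csc_k$. The operator
$$\tfrac32\partial_1^2+\sum_{k\ne1}\big(\cot_k\partial_k-\tfrac14\csc_k^2\big)\tag{11}$$
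multiplies $\mathcal Z$ by $1/8$, for every even $n$. This is the radial BPZ equation [FWY, §2.1; PW]. By the cotangent addition formula, it multiplies $\prod_{j<k}|\zeta_j-\zeta_k|^{2/3}$ by $-(n^2-1)/6$. Taking the quotient,
$$\Big(\tfrac32\partial_1^2+3(\partial_1\log\mathcal Z)\partial_1+\sum_{k\ne1}\cot_k\partial_k+A\Big)G=0.\tag{12}$$

**Proposition 4.1.** *If $S$ has $n$ marked points and $R/100\le r\le R/10$, then*
$$|\mathbb E_S\mathcal G(S_r)-\mathcal G(S)|\le CR^{-A-c}.$$

*Proof.* We use mesoscopic steps, as in [LSW]. Put $\eta=R^{-c_1/10}$. Let $\ell$ be a sufficiently small power of $\eta$, and let $s$ be a sufficiently small power of $\ell$. Write $\approx$ for equality up to $O(\eta^3\ell^{-C})$. All polygons below have conformal radius comparable to $R$.

**Step 1: the geometry of one step.** Start from a polygon with gap at least $s$, and explore from one marked point, say $x_1$. Let $t$ be the decrease in the logarithm of the conformal radius, and let $\Delta$ be the change in $\theta_1$. Stop when $t\ge\eta^2$, or $|\Delta|\ge\eta$, or the curve reaches $\Lambda_r$. A tilde denotes the values after the step. Put $\psi=\tilde\varphi\circ\varphi^{-1}$.

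By (2), revealing one tile removes a hull of diameter at most $d=CR^{-1/2}$ at the current marked point $\zeta$ in the disc. If this hull has capacity $t'$, then $t'=O(d^2)$. Its uniformizing map is
$$w+t'w\frac{\zeta+w}{\zeta-w}+O\big(t'd\,|w-\zeta|^{-2}\big)\qquad(|w-\zeta|\ge Cd).$$
This standard small-hull estimate extends across the circle by reflection.

By induction over the tiles, points initially at distance at least $C\eta$ from $\zeta_1$ move by less than $\eta$ and are never removed. In particular, all $n$ marked points survive. Summing the estimate, any boundary point $p$ at angular distance at least $\ell/2$ from $\theta_1$ satisfies
$$\tilde\theta_p\approx\theta_p+t\cot_p,\qquad\log|\psi'(\zeta_p)|\approx-\tfrac t2\csc_p^2.\tag{13}$$
Also $t=O(\eta^2)$ and $\Delta=O(\eta)$.

**Step 2: exact martingales.** Let $y,z$ be boundary vertices on the same side of $x_1$, at angular distances between $\ell/2$ and $3\ell$ from it. Put
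$$M_{yz}=\frac{\langle x_1\cdots x_nyz\rangle}{\langle x_1\cdots x_n\rangle}.$$
This is the expectation of the Boltzmann factor for flipping the boundary signs between $y$ and $z$. The step does not touch that arc, so $\mathbb E\tilde M_{yz}=M_{yz}$.

We must control the unknown factors in Proposition 3.1. Put
$$\lambda_p=\frac{\tilde\alpha_p}{\alpha_p|\psi'(\zeta_p)|^{1/2}}.$$
First take $y,z$ at angular distance of order $\eta^6$. The Pfaffian expansion gives $M_{yz}=\langle yz\rangle(1+O(\eta^6\ell^{-C}))$, both before and after the step. So the ratio $\widetilde{\langle yz\rangle}/\langle yz\rangle$ has mean $1-O(\eta^6\ell^{-C})$. By Griffiths' inequality it is at most $1$. By Proposition 3.1 it equals $\lambda_y\lambda_z(1+O(\eta^6\ell^{-C}))$.

Markov's inequality now gives $\lambda_y\lambda_z\approx1$ outside an event of probability $O(\eta^3\ell^{-C})$. Apply this to the three pairs in a triple of nearby points. Each individual $\lambda_p\approx1$, with the same type of exception.

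Now take $y,z$ at angles $\theta_1\pm\ell$ and $\theta_1\pm2\ell$, up to $O(R^{-1/2})$. Griffiths' inequality gives $\lambda_y\lambda_z\le C$ always, so the exceptional event is negligible. Let $f=\mathcal Z(\theta,\theta_y,\theta_z)/\mathcal Z(\theta)$, with the points put in cyclic order. The martingale identity becomes
$$\mathbb E\big[|\psi'(\zeta_y)\psi'(\zeta_z)|^{1/2}\tilde f\,\big]\approx f.$$

**Step 3: drift and variance.** Expand the last relation using (13). Then use the equations for the operator (11) with $n$ and with $n+2$ points. We obtain
$$\mathbb E[\Delta-3t\,\partial_1\log\mathcal Z]\;\partial_1f+\tfrac12\mathbb E[\Delta^2-3t]\;\partial_1^2f\approx0.\tag{14}$$
The Pfaffian expansion reads
$$f=\frac{\mathcal Z(\theta_z,\theta_2,\dots)}{|\zeta_1-\zeta_y|\,\mathcal Z(\theta)}-\frac{\mathcal Z(\theta_y,\theta_2,\dots)}{|\zeta_1-\zeta_z|\,\mathcal Z(\theta)}+f_0,$$
where the first two $\theta_1$-derivatives of $f_0$ are $O(s^{-C})$. Therefore
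$$\partial_1f=\pm\tfrac34\ell^{-2}(1+o(1)),\qquad\partial_1^2f=\tfrac74\ell^{-3}(1+o(1)).$$
The two choices of sign in (14) give
$$\mathbb E\Delta\approx3(\partial_1\log\mathcal Z)\,\mathbb Et,\qquad\mathbb E\Delta^2\approx3\,\mathbb Et.\tag{15}$$
By (12), (13) and (15), the expected change of $\mathcal G$ in one step is $O(R^{-A}\eta^3\ell^{-C})$.

**Step 4: summation.** Perform such steps from each marked point in turn. Stop on reaching $S_r$, or when the gap at the start of a step is less than $s$. Let $k$ be the number of steps.

All but at most $n$ steps have $t+\Delta^2\ge\eta^2$, and the sum of the values of $t$ is bounded. By (15),
$$\eta^2(\mathbb Ek-n)\le C+C\eta^3\ell^{-C}\,\mathbb Ek.$$
Thus $\mathbb Ek\le C\eta^{-2}$, and the total error is $O(R^{-A}\eta\ell^{-C})$.

Suppose we stopped with gap less than $s$. Then $G\le Cs^{2/3}$ at that time. On the event of Lemma 2.3, either $K_r<n$, or some arc of $S_r$ has harmonic measure $O(\sqrt s)$. The reason is that such an arc lies within a tile of the region cut off by the small interface. By (10), the conditional mean of $\mathcal G(S_r)$ is $O(R^{-A}s^c)$. So this case also contributes $O(R^{-A-c})$. ∎

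## 5. Estimates up to constants

**Proposition 5.1.** *Let $S$ have $n$ marked points, and let $r_0\le r\le R/10$, where $r_0$ is a large constant. Then*
$$|\mathbb E_S\mathcal G(S_r)-\mathcal G(S)|\le Cr^{-c}R^{-A},\tag{16}$$
$$\mathbb P_S(K_r=n)\le(r/R)^A\big(\tfrac14+CG(\theta)\big).\tag{17}$$

*Proof.* The image of $\Lambda_{R/10}$ stays a fixed distance from $\partial\mathbb D$. So Lemma 2.3 and (10) give, for every $\varepsilon>0$ and all sufficiently large $R$,
$$\mathbb P_S(K_{R/10}=n)\le\varepsilon+C_\varepsilon G(\theta).\tag{18}$$
Take scales $r_1>r_2>\cdots$ with ratio $10$, starting in $(R/100,R/10]$ and ending at $r$. Put
$$u_k=\mathbb E\mathcal G(S_{r_k}),\qquad v_k=r_k^{-A}\,\mathbb P(K_{r_k}=n).$$
Proposition 4.1 and (18), with $\varepsilon=10^{-A}/2$, give
$$|u_{k+1}-u_k|\le Cr_k^{-c}v_k,\qquad v_{k+1}\le\tfrac12v_k+C'u_k.$$
Thus $\max(v_k,2C'u_k)$ grows by a factor at most $1+Cr_k^{-c}$ at each step, and it remains $O(R^{-A})$. Summing the first inequality gives (16).

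We also obtain $\mathbb P_S(K_r=n)\le C(r/R)^A$. Apply this to $S_{R/10}$, and use (18) with a small $\varepsilon$, to get (17). ∎

Let $S$ be a box with evenly spaced marked points. Since $\mathcal G(S_m)\le Cm^{-A}\mathbf 1_{E_m}$, (16) gives
$$\mathbb P_S(E_m)\ge c(m/R)^A\qquad(m_0\le m\le R/10).\tag{19}$$

**Proposition 5.2.** *For a polygon containing $\Lambda_L$, with any number of marked points, and for $1\le r\le L$,*
$$\mathbb P(K_r\ge n)\le C(r/L)^A,\qquad\mathbb P(K_r\ge n+2)\le C(r/L)^{A+2}.$$

*Proof.* Since $A_{N+1}\ge A_N+2$, it suffices to prove the first bound for every $N$. Write $p(r)=\mathbb P(K_r\ge n)$. We first show that
$$\mathbb P(K_r\ge n+2)\le C(r/L)^cp(r).\tag{20}$$

Explore from the marked points in cyclic order, and stop as soon as $n$ curves have reached $\Lambda_r$. Any further crossing lies in the sector between the last and the first of them. Consecutive crossings have opposite orientations and $n$ is even. So the two sides of this sector have the same sign, say $+$.

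The completed curves bordering the sector also show it the sign $+$. Indeed, along its boundary the sign changes only at unexplored marked points, and no completed curve occurs between two of those. A further crossing would carry a $-$ path through the sector, so Lemma 2.2 gives (20).

Now decompose $\{K_r\ge n\}$ according to the smallest scale $s\in\{2r,4r,\dots\}$, $s\le L$, with $K_s\le n$ failing to hold beyond it: that is, let $s$ be the largest such scale with $K_s\ge n+2$. If there is no such $s$, the polygon at the top scale has exactly $n$ marked points, and (17) applies to it. If $s\le L/2$, then $K_{2s}=n$.

To apply the Markov property, index the decomposition by the first scale $s'$, going inwards, at which $K_{s'}=n$. Given $S_{s'}$, the probability of reaching $\Lambda_r$ is at most $C(r/s')^A$ by (17). Unless $s'$ is the top scale, $K_{2s'}\ge n+2$. If no such $s'\ge2r$ exists, then $K_{2r}\ge n+2$. With (20), we obtain
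$$p(r)\le C(r/L)^A+C\sum_{s=2r,4r,\ldots\le L}(r/s)^A(s/L)^c\,p(s).$$
Since $\sum_s(s/L)^c\le C$, the discrete Gronwall inequality bounds $p(r)(L/r)^A$. ∎

The two-sided bound in Theorem 2 follows from Proposition 5.2, (19) and Lemma 2.1.

## 6. Proof of Theorem 1

Put $h(S)=m^{-A}\mathbb E_S[\Psi\mathbf 1_E]$, with $h=0$ if there are fewer than $n$ marked points. Then $h(S)=\mathbb E_Sh(S_r)$ for $r\ge m$.

For any polygon containing $\Lambda_r$, with $r\ge2m$, explore to $\Lambda_{2m}$. Proposition 5.2 and Lemma 2.1 give
$$\mathbb E[\Psi;K_m\ge n]\le C(m/r)^A.\tag{21}$$
On $r$-states write $\hat h=r^Ah$ and $\hat G=r^A\mathcal G$. Both are bounded by a constant $B$.

### 6.1 A kernel that forgets the outer domain

The following construction adapts the "faces" of [GPS]. Let $\rho$ be small and $r/m$ large. Let $S$ be an $(r/\rho)$-state, and put $L=r/(10\rho)$.

Reveal all spins outside $\Lambda_L$. This turns $\Lambda_L$ into a polygon $S'$, with crossing numbers $K'$. Define a measure on $r$-states by
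$$\mu_S=\rho^{-A}\,\mathbb P_S\big(S'_r\in\cdot\,,\ K'_r=K_r=n\big).$$

**Lemma 6.1.** *The following hold, with constants independent of $\rho,r,m,E,\Psi$.*

*(a) For $f=\hat h$ and $f=\hat G$, we have $|f(S)-\mu_S(f)|\le C(\rho^c+r^{-c})$.*

*(b) $\mu_S(1)\le\frac14+C_1\hat G(S)$.*

*(c) For each $g>0$ there is a measure $\nu$, depending on $r,\rho,g$ but not on $S$, such that $\nu(\hat G)\ge c(g)>0$ and $\mu_S\ge\nu$ whenever $\hat G(S)\ge g$.*

*Proof.* Part (b) follows from (17).

(a) On $\{K'_r=K_r=n\}$, the interfaces of $S'_r$ continue those of $S$. So this event contributes exactly $\mu_S(\hat h)$ to $\hat h(S)$. The rest of $E$ requires $K'_r\ge n+2$. By Proposition 5.2 and (21), it contributes $O(\rho^2)$.

For $\hat G$, start from (16) and put $t=\sqrt{rL}$. By Proposition 5.2, the event $\{K'_t\ge n+2,\ K_r=n\}$ has probability $O(\rho^{A+1})$, so it can be discarded.

On $\{K'_t=K_r=n\}$, the domain of $S'_r$ is contained in that of $S_r$. The two have the same marked points, and the additional boundary lies outside $\Lambda_t$. By Beurling's estimate, the harmonic measures of corresponding arcs differ by $O((r/t)^{1/2})$. So do the logarithms of the conformal radii. Hölder continuity of $G$ finishes (a).

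(c) Fix radial tubes $U_1,\dots,U_n$ from $\partial\Lambda_{8L}$ to $\Lambda_{L/2}$, with widths and mutual distances of order $L$. Put $T=S'_{L/2}$. Let $\mathcal H$ be the event that:

- $K'_{L/2}=n$ and $T$ has gap at least a small constant $c$;
- each $U_j$ contains a path of sign $(-1)^j$ from a neighbour of $\Lambda_{L/2}$ to $\partial\Lambda_{4L}$.

This event depends only on the spins in $\Lambda_{4L}$.

*Connecting to the boundary.* Suppose $\hat G(S)\ge g$, so that the gap is bounded below. In the disc, join the images of the $U_j\cap(\Lambda_{4L}\setminus\Lambda_{3L})$ to the middles of boundary arcs with matching signs. Use separated corridors of width $c(g)$ that avoid the image of $\Lambda_{2L}$ and of the other tubes inside $\Lambda_{4L}$.

Brownian motion follows the preimage of a corridor to $\partial D$ with probability at least $c(g)$. By Beurling's estimate, there is therefore such a path inside $B(0,C(g)L)$. Stop it at its first point $z_j$ at distance $\varepsilon L$ from $\partial D$.

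Let $W_j$ consist of three pieces: the $(\varepsilon L/2)$-neighbourhood of this path, a rectangle lying across $U_j$ at its start, and the component of $D\cap B(z_j,100\varepsilon L)$ containing $z_j$. For small $\varepsilon=\varepsilon(g)$, (2) shows that the $W_j$ are disjoint, and that each touches $\partial D$ only along its own arc.

Let $\mathcal B_j$ be the event that $W_j$ contains a transversal crossing of $U_j$ of sign $(-1)^j$, connected within $W_j$ to that arc. A bounded number of RSW crossings along the path bring the connection to within $\varepsilon L$ of $z_j$. Lemma 2.2, in an annulus around $z_j$ that surrounds a boundary point, joins it to the boundary. By FKG, $\mathcal B_j$ has probability at least $c(g)$, given any spins outside $W_j$.

For a set $\mathcal T$ of polygons, the event $\{T\in\mathcal T\}\cap\mathcal H$ is monotone in the spins of $W_j$, in the same direction as $\mathcal B_j$. Apply FKG in each $W_j$ in turn. On $\mathcal H\cap\bigcap_j\mathcal B_j$, the alternating arms force $K_{L/2}=n$. With Lemma 2.1, we get
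$$\mathbb P_S\big(T\in\mathcal T,\ K'_{L/2}=K_{L/2}=n\big)\ge c(g)\,\mathbb P_{S^\circ}(T\in\mathcal T,\ \mathcal H).\tag{22}$$
Here $S^\circ$ is the box $\Lambda_{8L}$ with one marked point at the outer end of each tube.

*The reference event.* We have $\mathbb P_{S^\circ}(\mathcal H)\ge c$. Indeed, place crossings of opposite signs along the two sides of each tube, attached to the boundary as above. They force each interface to stay in its tube until it reaches $\Lambda_{L/2}$.

Condition on $n$ explored curves that stay in their tubes. Lemma 2.2, applied in each sector, excludes further crossings of $\Lambda_L\setminus\Lambda_{L/2}$ with probability at least $c$. The gap of $T$ is bounded below, because Brownian motion can leave $\Lambda_{L/2}$ between two given adjacent tubes and then go around it.

Finally, continue the exploration from $T$ to scale $r$. After multiplication by $\rho^{-A}$, the right side of (22) yields a measure $\nu\le\mu_S$. By (16), $\nu(\hat G)\ge c(g)$ for large $r$. ∎

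### 6.2 Contraction

We use a weighted norm, as in the proof of Harris' theorem in [HM]. Take $g=1/(16C_1)$. Scale $\nu$ down so that $\nu(\hat G)=2Bb$ for a constant $b\in(0,1)$. Put $\lambda=b/(2C_1)$ and $V=\hat G+\lambda$, and define
$$a(r)=\min_{k\in\mathbb R}\ \sup_{r\text{-states}}\frac{|\hat h-k\hat G|}V.$$
This is bounded. So is a minimizer $k_r$, because some $r$-state has $\hat G\ge c$.

Let $f=\hat h-k_r\hat G$ and $a=a(r)$. Suppose $\nu(f)\ge0$; the other case is symmetric. We always have $|\mu_Sf|\le a\mu_SV$. If $\hat G(S)\ge g$, then also
$$\mu_Sf\ge-a(\mu_S-\nu)V\ge-a\mu_SV+2aBb.$$
In both cases, $\mu_Sf\ge-a\mu_SV+2ab(\hat G(S)-g)$. By Lemma 6.1(a),(b) and our choice of constants,
$$\begin{aligned}|\mu_Sf-ab\,\hat G(S)|&\le a\big(\mu_SV-b\,\hat G(S)+2bg\big)\\&\le a\big((1-\tfrac b2)\hat G(S)+\tfrac\lambda2\big)+C(\rho^c+r^{-c}).\end{aligned}$$
Another use of Lemma 6.1(a) gives
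$$a(r/\rho)\le(1-b/2)\,a(r)+C(\rho^c+r^{-c}).$$

Given $r=me^u$ with $u$ large, take $\rho=e^{-\sqrt u}$. Iterate $\lfloor\sqrt u/2\rfloor$ times, ending at scale $r$. This gives $a(r)\le Ce^{-c\sqrt u}$. By (16) and (17), every polygon with $n$ marked points and $R\ge10r$ then satisfies
$$|h(S)-k_r\mathcal G(S)|\le Ce^{-c\sqrt u}R^{-A}.$$

Apply this to arbitrarily large boxes with evenly spaced marked points. It shows that $k_r$ has a limit $k_\infty\ge0$, with $|k_r-k_\infty|\le Ce^{-c\sqrt u}$. Taking $r=R/10$ proves (1), with $\mathfrak c=m^Ak_\infty$. For bounded $R/m$, (1) follows from (21).

The lower bound on $\mathfrak c(E_m)$ follows from (19). For $N=1$, the symmetries of the tiling show that the four long edges of the tile of $0$ have the same constant $\mathfrak c_1$. If it were zero, translating (1) would give probability $o(R^{-A})$ for every long edge near $\Lambda_{m_0}$. This contradicts (19). ∎

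## 7. The limit in Theorem 2

We use two published scaling limits.

- The $N$ interfaces in a square with alternating boundary conditions converge in law; see [BPW, PW] and [FWY, Proposition 3.1].
- The collection of interface loops with $+$ boundary conditions converges in law, with macroscopic loops matched in the uniform metric modulo reparametrization [BH].

The rule at checkerboard plaquettes does not affect these limits; see [CDHKS, BH]. In the first case, our curves are squeezed between those given by the two extreme rules, which have the same limit.

First, $\mathfrak c(E_m)/m^A$ converges as $m\to\infty$. Indeed, in a square of size $L$, the probability of $E_{\varepsilon L}$ converges for all but countably many $\varepsilon$. By (1), the upper and lower limits of $\mathfrak c(E_m)/m^A$ differ by a quantity that tends to zero with $\varepsilon$. The limit is positive by Theorem 1.

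Next put $\Pi(m,L)=L^A\pi_N(m,L)/\mathfrak c(E_m)$. Let $S$ be $\Lambda_L$ with boundary spins sampled from the full-plane measure, and let $r=\sqrt\varepsilon L$. Theorem 1 and Proposition 5.2 give, uniformly for $m_0\le m\le2\varepsilon L$,
$$\Pi(m,L)=L^A\,\mathbb E[\mathcal G(S_r);K_r=n]+o_\varepsilon(1).\tag{23}$$
Here $o_\varepsilon(1)\to0$ as $\varepsilon\to0$. The main term does not depend on $m$.

Finally, for small $\eta>0$,
$$\limsup_{L\to\infty}\pi_N(\varepsilon L,L)\le\liminf_{L\to\infty}\pi_N\big((1+\eta)\varepsilon L,(1-\eta)L\big).$$
In $\Lambda_{ML}$ with $+$ boundary this follows from convergence of the loops, since crossings of an annulus persist, under a small perturbation, in a narrower annulus. Lemma 2.1 lets us send $M\to\infty$.

Combining these three facts, for fixed $m\ge m_0$,
$$\limsup_L\Pi(m,L)\le\Big(\frac{1+\eta}{1-\eta}\Big)^A\liminf_L\Pi(m,L)+o_\varepsilon(1).$$
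Let $\eta,\varepsilon\to0$. The limit is positive and finite by the two-sided bound. ∎

## 8. Proof of Theorem 3

Here $N=1$ and $A=5/8$. By [CDHKS], we can couple so that $\gamma_\delta$ converges almost surely, modulo reparametrization, to an $\mathrm{SLE}_3$ curve $\gamma$. We use the following results of [LR], transported to $\Omega$ by conformal covariance.

- For a constant $\hat c>0$, we have $\mathbb P(\operatorname{dist}(z,\gamma)\le\varepsilon)\sim\hat c\,\varepsilon^A\mathcal G_\Omega(z)$. Here $\mathcal G_\Omega(z)$ is $\mathcal G$ computed in $\Omega$ with centre $z$.
- The measures $\varepsilon^{-A}\mathbf 1\{\operatorname{dist}(z,\gamma)\le\varepsilon\}\,d^2z$ converge vaguely in $\Omega$, almost surely, to the Minkowski content measure $\mathfrak m$ of $\gamma$. The function $t\mapsto\mathfrak m(\gamma[0,t])$ is continuous and strictly increasing.

Let $\mathfrak c_m^\circ$ be the constant of Theorem 1 for the event that the interface comes within distance $m$ of $0$. Apply (1) with $m=\varepsilon/\delta$, and let $\delta\to0$ and then $\varepsilon\to0$. The first fact gives $\mathfrak c_m^\circ/m^A\to\hat c$.

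For a site $z$, let $X_z$ be the number of the top and right long edges of its tile that the interface uses, divided by $2\mathfrak c_1$. Let $Y_z$ be the indicator that the interface comes within lattice distance $m=\varepsilon/\delta$ of $z$, divided by $\mathfrak c_m^\circ$. Put $Z_z=\delta^{-A}(X_z-Y_z)$.

Following the second-moment scheme of [GPS], we show that for $f\in C_c(\Omega)$,
$$\lim_{\varepsilon\to0}\limsup_{\delta\to0}\mathbb E\Big[\Big(\delta^2\sum_zf(\delta z)Z_z\Big)^2\Big]=0.\tag{24}$$
Constants may now depend on $f$ and $\Omega$.

**Nearby pairs.** Put $d=\delta\max(1,|z-z'|)$. Proposition 5.2, applied in disjoint boxes around $z$ and $z'$, gives
$$\mathbb E|Z_zZ_{z'}|\le Cd^{-2A}.$$
When $d\le100\varepsilon$, the terms involving $Y$ are instead bounded by $C\varepsilon^{-A}$ using a single box, which gives the same estimate. Since $2A<2$, the pairs with $d\le d_0$ contribute $O(d_0^{3/4})$ to (24).

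**Distant pairs.** Let $d>d_0$, with $d_0$ small and fixed. Put $L=d_0/(10\delta)$ and $r=\sqrt{mL}$. Reveal all spins outside $z+\Lambda_L$, and explore this box down to $z+\Lambda_r$. There are three cases.

- If $K_r=0$, then $Z_z=0$.
- If $K_r=2$, the two tips must be joined through the remaining polygon. The revealed data therefore determine $Z_{z'}$, and whether the main interface uses these tips. If it does not, $Z_z=0$. If it does, the main terms of (1) for $X_z$ and $Y_z$ cancel. The conditional mean of $X_z-Y_z$ is then $o_\varepsilon(1)r^{-A}$. This case has probability $O((r/L)^A)$.
- The case $K_r\ge4$ has probability $O((r/L)^{A+2})$. On it, the conditional mean of $X_z+Y_z$ is $O(r^{-A})$.

These probability bounds are uniform in the spins outside the box. Also, $|Z_{z'}|$ is dominated by normalized indicators of two-arm events in $z'+\Lambda_L$. Those depend only on the outside spins and have mean $O(d_0^{-A})$. Hence
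$$|\mathbb EZ_zZ_{z'}|\le Cd_0^{-2A}\big(o_\varepsilon(1)+\varepsilon/d_0\big).$$
Letting $\varepsilon\to0$ and then $d_0\to0$ proves (24).

**Convergence of the measures.** Let $\mathfrak m_\delta$ give mass $\delta^{11/8}$ to each long edge of $\gamma_\delta$. For fixed $\varepsilon$, the $Y$-part of the sum in (24) converges to
$$\hat c^{-1}\varepsilon^{-A}\int f(z)\,\mathbf 1\{\operatorname{dist}(z,\gamma)\le\varepsilon\}\,d^2z.$$
So (24) gives $\mathfrak m_\delta(f)\to c_*\mathfrak m(f)$ in probability, with $c_*=2\mathfrak c_1/\hat c$.

By Proposition 5.2 and the Lipschitz assumption, the expected $\mathfrak m_\delta$-mass within distance $t\ge\delta$ of $\partial\Omega$ is $O(t^{3/8})$. Thus $\mathfrak m_\delta\to c_*\mathfrak m$ weakly in probability, including total masses.

**Convergence of the clocks.** Choose parametrizations on $[0,1]$ in which $\gamma_\delta\to\gamma$ uniformly, and pull $\mathfrak m_\delta$ back to $[0,1]$. Every subsequential limit pushes forward under $\gamma$ to $c_*\mathfrak m$. Since $\gamma$ is simple, this determines the limit.

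Its distribution function $c_*\mathfrak m(\gamma[0,t])$ is continuous and strictly increasing. The discrete clocks and their inverses therefore converge uniformly in probability. This gives convergence of the parametrized curves and of their durations. ∎
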